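\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mc}{\mathcal}
\newcommand{\Abar}{\overline{A}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title{Noetherian Koszul algebras of global dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rogalski and Sierra found noetherian Koszul algebras of global dimension 4 that are not Artin-Schelter regular. We prove that their construction accounts for every such algebra. Over an algebraically closed field, a noetherian Koszul algebra of global dimension 4 is a domain with Hilbert series $1/(1-s)^4$. If it is not regular, then it is the algebra of a de Jonqui\`eres transformation of $\PP^1\times\PP^1$ whose coefficients are linear on the base.

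It follows that strongly noetherian Koszul algebras of global dimension at most 4 are regular, which answers a question of Rogalski and Sierra in this range. Over $\overline{\mathbb F}_p$ the noetherian property already suffices. In higher dimension we obtain the same answer for algebras with enough modules of GK-dimension 1.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\kk$ be an algebraically closed field. All graded algebras in this paper are connected and finitely generated, and \emph{noetherian} means left and right noetherian. A graded algebra $A$ of finite global dimension $d$ and finite GK-dimension is \emph{Artin-Schelter (AS) regular} if it satisfies the \emph{Gorenstein condition}: $\Ext^i_A(\kk,A)$ is zero for $i\neq d$ and one-dimensional for $i=d$.

A commutative graded algebra of finite global dimension is a polynomial ring, so it is automatically Gorenstein and a domain. It is a basic problem to decide how much of this survives for noetherian algebras. Stephenson and Zhang \cite{SZ1,SZ2} proved that a noetherian Koszul algebra of global dimension at most 3 is AS-regular. Rogalski and Sierra \cite{RS} then showed that this is false in dimension 4. Their examples come from one particular family of birational maps of $\PP^1\times\PP^1$, and it has not been known whether they are typical of the failure or only its first instance.

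We show that in dimension 4 there is no other kind of failure. To state the result, let $\sigma$ be an automorphism of $\kk(v)$, and let $\alpha,\beta,\gamma,\delta\in\kk+\kk v$ satisfy $\Delta:=\alpha\delta-\beta\gamma\neq0$. We regard $\Delta$ as a binary quadratic form, so that it has two zeros on $\PP^1$, counted with multiplicity. Define an automorphism $\varphi$ of $\kk(u,v)$ and a graded algebra $R(\varphi)$ by
\begin{equation}\label{eq-R}
\varphi(v)=\sigma(v),\qquad \varphi(u)=\frac{\alpha u+\beta}{\gamma u+\delta},\qquad
R(\varphi):=\kk\ang{t,ut,vt,uvt}\subseteq\kk(u,v)[t,t^{-1};\varphi].
\end{equation}
The examples of \cite{RS} are the very general members of a two-parameter family of these algebras.

\begin{theorem}\label{thm-main}
Let $A$ be a noetherian Koszul algebra of global dimension $4$.
\begin{enumerate}
\item $A$ is a domain, with Hilbert series $1/(1-s)^4$.
\item If $A$ is not AS-regular, then $A\cong R(\varphi)$ for some $\varphi$ as in \eqref{eq-R}, and each zero of $\Delta$ has an infinite $\sigma$-orbit.
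\end{enumerate}
\end{theorem}

Thus the failure of a homological condition forces $A$ to be birationally commutative. This holds in every characteristic, and it does not depend on a classification of the regular algebras of dimension 4, which is still incomplete; see \cite{BILN}. Since every automorphism of $\PP^1$ over $\overline{\mathbb F}_p$ has finite order, we obtain at once:

\begin{corollary}
A noetherian Koszul algebra of global dimension $4$ is AS-regular if it is not birationally commutative, or if $\kk=\overline{\mathbb F}_p$. \qed
\end{corollary}

Part (1) of the theorem is a case of an old problem, going back to Ramras \cite{Ra}: must a noetherian local (or graded) ring of finite global dimension be a domain? Snider \cite{Sn} proved this in dimension 3. In dimension 4, Artin, Tate and Van den Bergh \cite{ATV2} proved it for AS-regular algebras of GK-dimension 4. For other work on when Koszul algebras are domains, see \cite{RR}. Without the noetherian hypothesis, a Koszul algebra of global dimension 4 need not even have four generators \cite{IS}.

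An algebra $A$ is \emph{strongly noetherian} if $A\otimes C$ is noetherian for every commutative noetherian algebra $C$. Rogalski and Sierra end \cite{RS} by asking whether a strongly noetherian Koszul algebra of finite global dimension must satisfy the Gorenstein condition. We answer this in the dimension where the question arose.

\begin{theorem}\label{thm-strong}
Over any field, a strongly noetherian Koszul algebra of global dimension at most $4$ is AS-regular.
\end{theorem}

We do not settle the question in dimension 5 or more. There we have the following result, which needs no Koszul hypothesis.

\begin{theorem}\label{thm-higher}
Let $A$ be a strongly noetherian graded algebra of finite global dimension, generated in degree $1$. Suppose that every infinite-dimensional finitely generated graded left $A$-module has a graded quotient of GK-dimension $1$. Then $A$ is AS-regular.
\end{theorem}

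We now outline the proof of Theorem~\ref{thm-main}. The last syzygy of $\kk$ is a tensor $w\in A_1^{\otimes4}$. For a regular algebra it is the twisted superpotential of \cite{BSW}. Cutting $w$ after its first, second or third factor gives three matrices, and we call the triple of their ranks the \emph{type} of $A$. The regular algebras are those of type $(4,6,4)$.

We use two tools. The first is that a subspace of a division ring with very small products is a geometric progression. This leaves only two more types, $(3,4,3)$ and $(2,2,2)$. The second is that the noetherian property forces the Koszul complex to be exact along any shift-invariant curve of point modules. In type $(3,4,3)$ the algebra contains a quantum plane, and we use its cubic curve to violate this exactness. In type $(2,2,2)$ the algebra is birational to a noncommutative ruled surface, and the same obstruction appears unless that surface is commutative.

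\section{Notation and the Hilbert series}\label{sec-notation}

Until Section~\ref{sec-complete}, $A$ is a noetherian Koszul algebra of global dimension 4. Let $V:=A_1$, and let $W_2\subseteq V\otimes V$ be the space of relations. Put $W_0:=\kk$, $W_1:=V$, and $W_i:=\bigcap_j V^{\otimes j}\otimes W_2\otimes V^{\otimes(i-2-j)}$ for $i>2$. The Koszul complex $K_\bullet:=W_\bullet\otimes A$ is the minimal resolution of $\kk_A$, so $W_4\neq0$ and $W_5=0$. Our hypotheses also hold for $A^{op}$, and the \emph{mirror image} of a statement is the same statement for $A^{op}$.

We view tensors as multilinear forms on $V^*$, and write $r(p,\cdot)$ and so on for contractions. The \emph{left support} of $r\in V^{\otimes i}$ is the smallest subspace $U$ with $r\in U\otimes V^{\otimes(i-1)}$; the \emph{right support} is defined similarly. Points of $\PP(V^*)$ are lines in $V^*$. Angle brackets around elements of a vector space denote their $\kk$-span, and $UU'$ is the span of the products of two subspaces.

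If $U,U'$ are nonzero finite-dimensional subspaces of a domain, then the kernel of $U\otimes U'\to UU'$ misses the Segre variety. This gives Hopf's inequality (compare \cite{EL}):
\begin{equation}\label{eq-hopf}
\dim UU'\geq\dim U+\dim U'-1.
\end{equation}

\begin{proposition}\label{prop-hilbert}
We have $h_A(s)=1/(1-s)^4$. There is a graded ideal $N$ such that $\Abar:=A/N$ is a domain and $h_{\Abar}$ has a pole of order $4$ at $s=1$.
\end{proposition}

\begin{proof}
Let $p(s):=\sum(-1)^i(\dim W_i)s^i=1/h_A(s)$. A noetherian graded algebra has subexponential growth \cite{SZ1}, so $p$ has no zero in the open unit disc. The absolute values of its zeros have product $1/\dim W_4$. Hence $\dim W_4=1$, all zeros lie on the unit circle, and $p$ is palindromic. Also $p(1)=0$, since $A$ is infinite-dimensional. With $n:=\dim V$ we get
\[
p(s)=(1-s)^2\bigl(1-(n-2)s+s^2\bigr),\qquad 2\leq n\leq4.
\]

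We construct $N$ by the multiplicity argument of \cite{ATV2}. A finitely generated graded module $M$ has a finite free resolution, so $e(M):=\lim_{s\to1^-}h_M(s)/h_A(s)$ is a nonnegative integer. It is additive in $M$. Let $N$ be the largest graded right ideal with $e(N)=0$. It is a two-sided ideal, and the mirror construction gives the same ideal. Every nonzero graded right ideal of $\Abar$ has $e=1$. So the right annihilator of a nonzero homogeneous element of $\Abar$ has $e=0$ and vanishes. Thus $\Abar$ is a domain, and $h_{\Abar}$ and $h_A$ have poles of the same order at $1$. In particular $\dim\Abar_1\geq2$.

If $n=2$, then $\dim A_2=2$, contrary to \eqref{eq-hopf}. If $n=3$, then the Hilbert function of $A$ begins $1,3,5,6,6,6$. By \eqref{eq-hopf}, $\dim\Abar_1=3$ would give $\dim\Abar_3\geq7$. So $\dim\Abar_1=2$ and $\dim\Abar_5\geq6$, which means that $N_1\neq0$ and $N_5=0$. Then some nonzero $a\in A$ has $Va=0$, and $K_4\to K_3$ kills $W_4\otimes a$. This is impossible, so $n=4$.
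\end{proof}

Thus $\dim W_i=\binom4i$. Fix $0\neq w\in W_4$, and let $V'$ and $V''$ be its left and right supports. Let $Q$ be the graded quotient ring of $\Abar$, and $D:=Q_0$. Every element of $D\smallsetminus\kk$ is transcendental over $\kk$.

Because $A$ is noetherian, $\Tor^A_i(\kk,M)$ is finite-dimensional for every finitely generated graded module $M$. In particular,
\begin{equation}\label{eq-exact}
K_\bullet\otimes_A\Abar\text{ has finite-dimensional homology, and }K_\bullet\otimes_AQ\text{ is exact.}
\end{equation}
Many of our contradictions will come from the following consequence of Proposition~\ref{prop-hilbert}:
\begin{equation}\label{eq-growth}
\dim\Abar_m\text{ is }O(m^3)\text{ but not }O(m^2).
\end{equation}
For example, if $L$ is the function field of a curve and $U\subseteq Lt\subseteq L[t,t^{-1};\sigma]$ is finite-dimensional, then $\dim U^m=O(m)$. So $\Abar$ is not a graded subalgebra of such a ring.

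\section{Subspaces with small products}

Lemma~\ref{lem-pencil} below is an easy noncommutative case of the linear Vosper theorem; see \cite{BSZ} for fields.

\begin{lemma}\label{lem-endo}
Let $v\in D\smallsetminus\kk$ and $F:=\kk(v)$. Let $0\neq x\in Q_1$ satisfy $xv\in Fx$, and suppose that $\dim(\Abar_1\cap Fx)\geq2$. Then $xF=Fx$, and $x\ang{1,v}=\ang{1,v}x'$ for some $x'\in Fx$.
\end{lemma}

\begin{proof}
We have $xf=\sigma(f)x$ for an endomorphism $\sigma$ of $F$. To show that $\sigma$ is onto, we may assume that $x,fx\in\Abar_1$ with $f\in F\smallsetminus\kk$. If $\sigma$ has degree greater than 1, then $f\notin\sigma^j(F)$ for some $j$. The $2^m$ elements $\prod_{i<m}\sigma^{ij}(f)^{\epsilon_i}\,x^{jm}$ with $\epsilon_i\in\{0,1\}$ are then linearly independent and lie in $\Abar_{jm}$, contrary to \eqref{eq-growth}. So $\sigma(v)$ is a fractional linear function of $v$, and both claims follow.
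\end{proof}

\begin{lemma}\label{lem-pencil}
Let $H\subseteq U\subseteq\Abar_1$, with $\dim H=2$ and $\dim UH\leq\dim U+1$. Then $U=x\ang{1,v,\dots,v^m}$ for some $v\in D\smallsetminus\kk$ and some $x$ with $x\kk(v)=\kk(v)x$. In particular $U\neq\Abar_1$.
\end{lemma}

\begin{proof}
Write $H=\ang{y,vy}$. Since $UH=(U+Uv)y$, the subspace $\{e\in U\mid ev\in U\}$ has codimension at most 1 in $U$. By induction on $j$, the conditions $ev,\dots,ev^j\in U$ define a subspace of codimension at most $j$. So $U=x\ang{1,\dots,v^m}$, where $m=\dim U-1$. Now $vy\in x\kk(v)=y\kk(v)$, and the mirror image of Lemma~\ref{lem-endo} applies. The last claim follows from \eqref{eq-growth}.
\end{proof}

\begin{lemma}\label{lem-three}
Let $U\subseteq\Abar_1$ have dimension $3$, and let $R$ be the kernel of $U\otimes U\to Q$.
\begin{enumerate}
\item If $\dim R\geq4$, then $\dim R=4$ and $U=\ang{1,v}x\ang{1,v}$, where $v\in D\smallsetminus\kk$ and $x\kk(v)=\kk(v)x$.
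\item If $\dim R\leq3$ and $0\neq w_0\in(R\otimes U)\cap(U\otimes R)$, then both supports of $w_0$ equal $U$, and $\kk\ang{U}/(R)$ is AS-regular of dimension $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). We have $\dim R=4$ by \eqref{eq-hopf}. The map $R\to U$, $r\mapsto r(\cdot,p)$, is a $3\times4$ matrix of linear forms in $p\in\PP(U^*)$. Matrices of rank at most 2 have codimension 2, so the rank drops at some $p$. Then $H:=\ker p$ has $\dim UH\leq4$. Apply Lemmas~\ref{lem-pencil} and~\ref{lem-endo}.

(2). Nonzero elements of $R$ have rank at least 2, because $Q$ is a domain. So both supports of $w_0$ have dimension at least 2. If the right support $H$ had dimension 2, then the contractions $w_0(p,\cdot,\cdot)$ would give two independent relations in $U\otimes H$, and Lemma~\ref{lem-pencil} would give $\dim R=4$. Hence both supports equal $U$, and
\[
R=w_0(U^*,\cdot,\cdot)=w_0(\cdot,\cdot,U^*).
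\]
By \cite[Theorem~1]{ATV1}, an algebra presented in this way is regular provided that $w_0(\cdot,p,\cdot)$ has rank at least 2 for all $p\neq0$. The displayed equality gives $\nu\in GL(U^*)$ with $w_0(p_1,p_2,p_3)=w_0(\nu p_3,p_1,p_2)$. So $w_0(\cdot,p,\cdot)$ has the same rank as the nonzero relation $w_0(\cdot,\cdot,p)$.
\end{proof}

We can now show that passing to $\Abar$ loses no generators.

\begin{proposition}\label{prop-N1}
We have $N_1=0$.
\end{proposition}

\begin{proof}
Suppose that $\Vbar:=V/N_1$ has dimension at most 3, and regard $\Vbar^*$ as a subspace of $V^*$. Let $F_i\subseteq W_i$ be spanned by the contractions of $w$ with elements of $\Vbar^*$ in its last $4-i$ factors, and let $b_i:=\dim F_i$. Then $F_\bullet\otimes\Abar$ is a subcomplex of $K_\bullet\otimes_A\Abar$.

If $F_1\neq0$, then some $w(p,\cdot,\cdot,\cdot)$ has a nonzero image $w_0\in\Vbar^{\otimes3}$. This is a syzygy among the quadratic relations of $\Abar$. Lemma~\ref{lem-pencil} (if $\dim\Vbar=2$) or Lemma~\ref{lem-three} (if $\dim\Vbar=3$) then gives $\dim\Abar_m=O(m^2)$. So $F_1=0$.

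By \eqref{eq-exact}, $F_2\otimes Q$ lies in the image of $W_3\otimes Q$, which has rank 3. Also $1\leq b_3\leq3$, and $F_3\otimes Q\to F_2\otimes Q$ has rank $b_3-1$. Thus $b_3-1\leq b_2\leq3$. If $b_3=1$, then this map is zero, so $b_2=0$. If $b_3=2$, then the right support $H\subseteq\Vbar$ of the image of $w$ in $V^{\otimes3}\otimes\Vbar$ has dimension 2. There are $b_2$ independent relations in $\Vbar\otimes H$, so $b_2=1$ by Lemma~\ref{lem-pencil}.

Therefore either $b_2=b_3-1$ or $b_2=b_3=3$. Put $F_3':=F_3$ in the first case and $F_3':=W_3$ in the second. In both cases $F_3'\otimes Q$ is the full preimage of $F_2\otimes Q$ in $W_3\otimes Q$. So the homology of
\[
0\to W_4\otimes\Abar\to F_3'\otimes\Abar\to F_2\otimes\Abar\to0
\]
embeds in that of $K_\bullet\otimes_A\Abar$, and is finite-dimensional. Hence $\bigl(b_2-(\dim F_3')s+s^2\bigr)h_{\Abar}(s)$ is a polynomial. This is impossible, since $h_{\Abar}$ has a pole of order 4.
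\end{proof}

From now on we regard $V$ as a subspace of $Q_1$. In particular, every nonzero element of $W_2$ has rank at least 2. We must still distinguish $W_2$ from the possibly larger kernel of $V\otimes V\to Q$.

\begin{lemma}\label{lem-loop}
Let $v\in D\smallsetminus\kk$ and $x\neq0$ satisfy $\ang{1,v}x\ang{1,v}\subseteq V$. Then the tensors
\[
e'v\otimes e-e'\otimes ve\qquad(e'\in\ang{x,vx},\ e\in\ang{x,xv})
\]
do not all lie in $W_2$.
\end{lemma}

\begin{proof}
Consider the matrix $X:=\left(\begin{smallmatrix}-xv&x\\-vxv&vx\end{smallmatrix}\right)$ over the tensor algebra of $V$. The entries of $X^2$ are among the given tensors. If they lie in $W_2$, then the entries of $X^5$ lie in $W_5=0$. But $\det X\neq0$ in the symmetric algebra of $V$, because $x$ is proportional to neither $xv$ nor $vx$. So $X^5\neq0$.
\end{proof}

\section{Invariant families of points}

The next proposition is the main way in which we use the noetherian property.

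\begin{definition}
An \emph{invariant family} is a triple $(C,\sigma,\pi)$, where $C$ is a finite set or a smooth projective curve (possibly disconnected), $\sigma$ is an automorphism of $C$, and $\pi:C\to\PP(V^*)$ is a morphism such that $W_2$ vanishes at $(\pi(c),\pi(\sigma c))$ for all $c\in C$.
\end{definition}

For example, let $A\to\kk(C)[t;\sigma^*]$ be a graded homomorphism, where $\kk(C)$ is the product of the function fields of the components of $C$. If the image of $V$ is nonzero on each component, then it defines an invariant family.

\begin{proposition}\label{prop-family}
Let $(C,\sigma,\pi)$ be an invariant family, and let $c\in C$.
\begin{enumerate}
\item $\pi(c)$ vanishes on neither $V'$ nor $V''$.
\item The only point $p$ with $W_2(p,\pi(c))=0$ is $\pi(\sigma^{-1}c)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $\sigma$ permutes the components of $C$ transitively. If $\pi$ is constant on every component, replace $C$ by its set of components. Let $\mc M:=\pi^*\mc O(1)$ and $\mc M_n:=\mc M\otimes\sigma^*\mc M\otimes\dots\otimes(\sigma^{n-1})^*\mc M$. If $C$ is a curve, the degree of $\mc M_n$ on each component tends to infinity. So in either case, a coherent sheaf tensored with $\mc M_n$ is globally generated and has no $H^1$ for $n\gg0$.

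The twisted homogeneous coordinate ring $B:=\bigoplus_nH^0(C,\mc M_n)$ is a left $A$-module. Let $\mc K$ be the complex of vector bundles $\mc K_i:=W_i\otimes\mc M_i^{-1}$, whose differential contracts the last factor of $W_i$ with $\pi\circ\sigma^{i-1}$. For $n\geq4$, the degree $n$ part of $K_\bullet\otimes_AB$ is $H^0(C,\mc K\otimes\mc M_n)$. Hence
\[
\Tor_i^A(\kk,B)_n=H^0\bigl(C,\mc H_i(\mc K)\otimes\mc M_n\bigr)\qquad\text{for }n\gg0.
\]
Clearly $\mc H_0(\mc K)=0$, so $B$ is a finitely generated $A$-module. Thus every $\Tor_i^A(\kk,B)$ is finite-dimensional, and so $\mc K$ is exact.

A bounded exact complex of vector bundles is exact on fibers. Exactness at $W_4$ says that no point of $\pi(C)$ vanishes on $V''$, and the mirror image gives the claim for $V'$. Exactness at $W_1$ says that $W_2(\cdot,\pi(c))=\ker\pi(\sigma^{-1}c)$, which gives (2).
\end{proof}

\begin{corollary}\label{cor-lines}
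Let $\Lambda_i$, for $i\in\ZZ/m$, be lines in $\PP(V^*)$. Suppose that on $\Lambda_i\times\Lambda_{i+1}$ all elements of $W_2$ restrict to multiples of one bilinear form $q_i$. Then every $q_i$ is nondegenerate, and the disjoint union of the $\Lambda_i$ is an invariant family.
\end{corollary}

\begin{proof}
Define $\sigma_i:\Lambda_i\to\Lambda_{i+1}$ as follows. If $q_i$ is nondegenerate, it is the isomorphism whose graph is $q_i=0$. Otherwise it is the constant map to a point $p$ with $q_i(\cdot,p)=0$. If the second case occurs, then the composite around the cycle is constant and so has a fixed point. We obtain a finite invariant family through $p$, and $W_2(p',p)=0$ for all $p'\in\Lambda_i$. This contradicts Proposition~\ref{prop-family}(2).
\end{proof}

\section{The three types}

Let $G_i\subseteq W_i$ be spanned by all contractions of $w$ in its last $4-i$ factors, and let $n_i:=\dim G_i$. Thus $G_1=V'$ and $n_3=\dim V''$. The \emph{type} of $A$ is $(n_1,n_2,n_3)$; passing to $A^{op}$ reverses it.

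Choose bases, and let $M_i$ be the $n_{i-1}\times n_i$ matrix over $V$ of the inclusion $G_i\subseteq G_{i-1}\otimes V$. Then $w=M_1M_2M_3M_4$ in the tensor algebra. The rows of each $M_i$ are linearly independent over $\kk$, as are its columns. The entries of $M_iM_{i+1}$ are contractions of $w$, so they lie in $W_2$.

By \eqref{eq-exact} and its mirror image, $M_3$ and $M_2$ have ranks $n_3-1$ and $n_1-1$ over $Q$. Since $M_2M_3=0$ over $Q$,
\begin{equation}\label{eq-ranks}
n_2\geq n_1+n_3-2.
\end{equation}
Moreover $n_1,n_2,n_3\geq2$, since otherwise some contraction of $w$ would be a relation of rank 1.

\begin{proposition}\label{prop-types}
One of the following holds.
\begin{enumerate}
\item $A$ has type $(4,6,4)$ and is AS-regular.
\item $A$ has type $(2,2,2)$.
\item $A$ has type $(3,4,3)$. Let $0\neq a\in V^*$ vanish on $V'$, and put $P:=W_2(a,\cdot)\subseteq V$. Then $\dim P=2$, $G_2=W_2\cap(V'\otimes V)$, and
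\[
w(\cdot,a,\cdot,\cdot)=x\otimes r,
\]
where $0\neq x\in V'$ and $r\in W_2$ has left support $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $n_1=n_3=4$, then $n_2=6$ by \eqref{eq-ranks}. This says that the Koszul dual of $A$ is a Frobenius algebra, which is equivalent to the Gorenstein condition \cite[Proposition~5.10]{Sm}.

If $n_3=2$, then the entries of $M_3M_4$ are $n_2$ independent relations in $V\otimes V''$. So $n_2=2$ by Lemma~\ref{lem-pencil}, and $n_1=2$ by \eqref{eq-ranks}. The case $n_1=2$ is the mirror image.

In the remaining case we may assume, by symmetry, that $n_1=3$ and $n_3\geq3$. Then $n_2\geq4$. Contraction with $a$ in the first factor kills $G_2$, so $\dim P\leq6-n_2\leq2$. If $w(\cdot,a,\cdot,\cdot)=0$, then $G_2\subseteq V'\otimes V'$. Lemma~\ref{lem-three}(1) then shows that $V'=\ang{1,v}x\ang{1,v}$ and that $G_2$ is the whole kernel of $V'\otimes V'\to Q$, contrary to Lemma~\ref{lem-loop}.

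So $W_3(a,\cdot,\cdot)\neq0$. This contraction kills $G_3$. Hence $n_3=3$, and $W_3(a,\cdot,\cdot)$ is spanned by a single element $r\in W_2\cap(P\otimes V)$. Since $w\in V'\otimes W_3$, we have $w(\cdot,a,\cdot,\cdot)=x\otimes r$ with $0\neq x\in V'$. Finally, $r$ has rank at least 2. So $\dim P=2$, $n_2=4$, and $G_2$ is the kernel of $W_2\to P$.
\end{proof}

\section{Type $(3,4,3)$ does not occur}

In this section we assume that $A$ has type $(3,4,3)$, and we use the notation of Proposition~\ref{prop-types}(3). The mirror image of that statement provides $0\neq b\in V^*$ vanishing on $V''$, a two-dimensional space $P':=W_2(\cdot,b)$, and a factorization
\[
w(\cdot,\cdot,b,\cdot)=r'\otimes y,
\]
where $0\neq y\in V''$ and $r'\in G_2$ has right support $P'$. We first note that
\begin{equation}\label{eq-nobase}
\text{no point of an invariant family vanishes on $P$, or on $P'$.}
\end{equation}
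Indeed, if $\pi(c)$ vanishes on $P$, then $W_2(a,\pi(c))=0$. So $\pi(\sigma^{-1}c)=a$ by Proposition~\ref{prop-family}(2), contrary to part (1) of that proposition.

We have $G_2(\cdot,a)=\kk x$. So $R:=G_2\cap(V'\otimes V')$ has dimension 3, and
\[
G_2=R\oplus\kk(x\otimes\xi-f),\qquad\text{with }a(\xi)=1\text{ and }f\in V'\otimes V'.
\]

\begin{lemma}\label{lem-plane}
Let $S:=\kk\ang{V'}/(R)$.
\begin{enumerate}
\item $S$ is AS-regular of dimension $3$, and $S\to\Abar$ is injective. Some contraction $w_0=w(\cdot,\cdot,\cdot,p)$ lies in $V'^{\otimes3}$ and has right support $V'$.
\item A homomorphism $\psi$ from $S$ to an algebra in which $\psi(x)$ is invertible extends to $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Since $\xi=x^{-1}f$ in $Q$, the algebra $\Abar$ lies in the graded quotient ring of the image $\overline S$ of $S$. A graded domain of GK-dimension 2 that is generated in degree 1 has graded quotient ring $L[t,t^{-1};\sigma]$, with $L$ the function field of a curve \cite[Theorem~0.1]{ASt}. So \eqref{eq-hopf} and \eqref{eq-growth} show that $\overline S$ has GK-dimension greater than 2. By Lemma~\ref{lem-three}(1), $R$ is therefore the whole kernel of $V'\otimes V'\to Q$.

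The right support of $r$ is a two-dimensional subspace of $V''$. Choose $p\in V^*$ vanishing on it but not on $V''$. Then $w_0:=w(\cdot,\cdot,\cdot,p)$ is nonzero, and $w_0(\cdot,a,\cdot)=0$. Hence $w_0\in(R\otimes V)\cap(V'\otimes G_2)$. Now $w_0(\cdot,\cdot,a)$ lies in $R\cap(V'\otimes x)$, which is zero because relations have rank at least 2. So $w_0\in(R\otimes V')\cap(V'\otimes R)$, and Lemma~\ref{lem-three}(2) applies. As $S$ is a domain of GK-dimension 3 \cite{ATV2}, its proper factors have GK-dimension at most 2. Thus $S=\overline S$.

(2). Extend $\psi$ to the tensor algebra of $V$ by $\psi(\xi):=\psi(x)^{-1}\psi(f)$, so that $\psi(G_2)=0$. Given $r_1\in W_2$, choose $p$ with $r(\cdot,p)=r_1(a,\cdot)\in P$. The tensor $w(\cdot,\cdot,\cdot,p)$ lies in $G_2\otimes V$. Its difference with $x\otimes r_1$ lies in $V\otimes W_2$ and is killed by $a$ in the middle factor, so it lies in $V\otimes G_2$. Thus $\psi(x)\psi(r_1)=0$, and $\psi(r_1)=0$.
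\end{proof}

We recall the geometry of $S$ from \cite{ATV1}. The zero locus of $R$ is the graph of an automorphism $\sigma$ of a subscheme $E\subseteq\PP(V'^*)=\PP^2$. Let $\mc L:=\mc O_E(1)$. Either $E=\PP^2$ and $S=B(E,\mc L,\sigma)$, or $E$ is a cubic divisor and $S/gS=B(E,\mc L,\sigma)$ for a normal element $g$ of degree 3.

\begin{lemma}\label{lem-cubic}
The scheme $E$ is a cubic, and $x$ vanishes on no component of $E$.
\end{lemma}

\begin{proof}
If $E=\PP^2$, then $V\subseteq x^{-1}S_2$ consists of sections of an invertible sheaf of degree 2 on $\PP^2$. So $\dim\Abar_m\leq\binom{2m+2}2$, contrary to \eqref{eq-growth}.

Suppose that $x$ vanishes on a component $Y$ of $E_{red}$. Restriction of $S_3$ to $Y$ kills $g$ and $xS_2$. Its image is a product of three spaces of dimension at least 2, so has dimension at least 4 by \eqref{eq-hopf}. But $\dim S_3/xS_2=4$. So $g\in xS_2$, and $V\subseteq S_4g^{-1}$. Then $\dim\Abar_m\leq\dim S_{4m}$, which again contradicts \eqref{eq-growth}.
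\end{proof}

It follows that $x$ is invertible in $\mc K(E)[t,t^{-1};\sigma^*]$, where $\mc K(E)$ is the total ring of fractions of $E$. By Lemma~\ref{lem-plane}(2), $A$ maps to this ring. Thus $\xi$ becomes a rational section of $\mc L$, and we obtain an invariant family $(C,\sigma,\pi)$, where $C$ is the normalization of $E_{red}$. By Proposition~\ref{prop-family}(1), $\xi$ has no pole on $C$. So the restriction of $\pi(c)$ to $V'$ is the image of $c$ in $E$. The mirror construction gives a regular algebra with relations $R''\subseteq V''\otimes V''$, a cubic $E''$, and an invariant family lying over $E''$.

\begin{proposition}\label{prop-no343}
There is no noetherian Koszul algebra of global dimension $4$ and type $(3,4,3)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: $r(b,\cdot)\neq0$.}
The tensor $r$ is a contraction of $w$ in its first two factors. So if $r(b,\cdot)=0$, then $r\in R''$ and $P\subseteq V''$. Let $p\in\PP(V''^*)$ vanish on $P$. Then $r(p,\cdot)=0$, so the linear forms $R''(p,\cdot)$ have a common zero, and $p\in E''$. A point of the invariant family over $p$ vanishes on $P$, contrary to \eqref{eq-nobase}.

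\smallskip\noindent\textbf{Step 2: the relations.}
We have
\[
x\otimes r(b,\cdot)=w(\cdot,a,b,\cdot)=r'(\cdot,a)\otimes y.
\]
So $r(b,\cdot)$ and $r'(\cdot,a)$ are nonzero multiples of $y$ and $x$. With $w_0$ as in Lemma~\ref{lem-plane}(1), $w_0(\cdot,\cdot,b)$ is a multiple of $r'$ and lies in $V'\otimes V'$. Since $r'\notin V'\otimes V'$, it is zero. Thus $b$ vanishes on $V'$. So $V'=V''$ and $E=E''$, and we may take $b=a$.

Now $y\in P$, since $r(a,\cdot)\in W_2(a,\cdot)$. Also $P\not\subseteq V'$, since $r(a,\cdot)\neq0$. Write $P=\ang{y,\eta}$ with $a(\eta)=1$, and similarly $P'=\ang{x,\xi}$ with $a(\xi)=1$. Up to scalars,
\[
r=\eta\otimes y-y\otimes z,\qquad r'=x\otimes\xi-z'\otimes x,\qquad\text{with }z,z'\in V'.
\]
We may use this $\xi$ above, with $f=z'\otimes x$. The subspace $R+\kk r+\kk r'$ has codimension 1 in $W_2$, and $\xi-\eta\in V'$.

\smallskip\noindent\textbf{Step 3: $x$ and $y$ vanish on a common finite orbit.}
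Let $Z_x$ and $Z_y$ be the zero sets of $x$ and $y$ on $E$. They are finite, by Lemma~\ref{lem-cubic} and its mirror image. For $c\in C$ we have
\[
\eta(c)\,y(\sigma c)=y(c)\,z(\sigma c).
\]
If $y(c)=0$, then $\eta(c)\neq0$ by \eqref{eq-nobase}, and so $y(\sigma c)=0$. Thus $\sigma(Z_y)=Z_y$, and similarly $\sigma(Z_x)=Z_x$.

On the scheme $E$, the relation $r'$ shows that $\xi$ is regular outside $Z_x$. The relation $r$ shows that $\eta$, and hence $\xi$, is regular outside $Z_y$. If $Z_x\cap Z_y$ were empty, then $\xi$ would agree on $E$ with some $\xi_0\in H^0(E,\mc L)=V'$. As $g$ has degree 3, we would have $x\xi_0=z'x$ in $S$, and so $\xi=\xi_0$ in $Q$. This is absurd. So $Z_x\cap Z_y$ contains a finite $\sigma$-orbit $O$.

\smallskip\noindent\textbf{Step 4: the contradiction.}
For $o\in O$, let $\Lambda_o\subseteq\PP(V^*)$ be the line of functionals whose restriction to $V'$ is a multiple of $o$. It contains $a$. The relations $R$, $r$ and $r'$ all vanish on $\Lambda_o\times\Lambda_{\sigma o}$, which leaves only one relation. By Corollary~\ref{cor-lines}, the lines $\Lambda_o$ form an invariant family. It passes through $a$, contrary to Proposition~\ref{prop-family}(1).
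\end{proof}

\section{Type $(2,2,2)$ is birationally commutative}\label{sec-ruled}

We now assume that $A$ has type $(2,2,2)$. Over $Q$, the matrices $M_2$ and $M_3$ have rank 1 and product zero. Their rows and columns are independent over $\kk$. So for some $v\in D\smallsetminus\kk$,
\[
M_2=\begin{pmatrix}-e_1'v&e_1'\\-e_2'v&e_2'\end{pmatrix},\qquad
M_3=\begin{pmatrix}e_1&e_2\\ve_1&ve_2\end{pmatrix},\qquad
M_4=\begin{pmatrix}z_1\\z_2\end{pmatrix}.
\]
Here $U:=\ang{e_1,e_2}$, $U':=\ang{e_1',e_2'}$ and $V''=\ang{z_1,z_2}$ are two-dimensional. Let $F:=\kk(v)$.

Apply Lemma~\ref{lem-pencil} to $H=\ang{1,v}e_1$, and its mirror image to $H=e_1'\ang{1,v}$. This shows that
\[
U'=\{e\in V\mid ev\in V\}\qquad\text{and}\qquad U=\{e\in V\mid ve\in V\}.
\]
The entries of $M_2M_3$ span the space $W^\circ\subseteq W_2$ generated by the tensors $e'v\otimes e-e'\otimes ve$ with $e'\in U'$ and $e\in U$. So Lemma~\ref{lem-loop} gives:
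\begin{equation}\label{eq-noloop}
\text{there is no }x\neq0\text{ with }\ang{1,v}x\ang{1,v}\subseteq V.
\end{equation}
Moreover $\dim W^\circ=4$. Indeed, if a nonzero element of $U'\otimes U$ with left support $U_1$ gave a dependence, then $U_1v=U_1$, which is impossible as $v$ is transcendental.

\begin{lemma}\label{lem-bimodule}
The $F$-bimodule $\mc V:=FVF\subseteq Q_1$ has left basis $e_1',e_2'$ and right basis $e_1,e_2$.
\end{lemma}

\begin{proof}
First, $FV$ has left dimension at most 2. This is clear if $U+vU=V$. Otherwise $U\cap vU\neq0$, so $U=\ang{e,ve}$ for some $e$, and $U+vU$ is a hyperplane of $V$ contained in $Fe$.

Next we show that $e_1',e_2'$ are left independent. Suppose that $U'=\ang{1,f}e'$ with $f\in F$.

If $e'v\in Fe'$, then $U'+U'v\subseteq Fe'$, and $Fe'=e'F$ by Lemma~\ref{lem-endo}. So $U'+U'v\neq V$ by \eqref{eq-growth}. Then $U'=\ang{e,ev}$ for some $e$. By Lemma~\ref{lem-endo} again, $U'+U'v=e\ang{1,v,v^2}$ has the form $\ang{1,v}x\ang{1,v}$, contrary to \eqref{eq-noloop}.

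If $e'v\notin Fe'$, then $V=\ang{1,f}e'\oplus\ang{1,f}e'v$. Since $e_1,ve_1\in V$, some nonzero $f_1\in\ang{1,f}$ has $vf_1\in\ang{1,f}$. Then $x=f_1e'$ contradicts \eqref{eq-noloop}.

Thus $FV=Fe_1'\oplus Fe_2'$, and this space is stable under right multiplication by $v$. Nonzero polynomials in $v$ act injectively on it, hence bijectively. So $FV=\mc V$. The mirror image gives the right basis.
\end{proof}

Let $q:=e_1\otimes z_1+e_2\otimes z_2\in\mc V\otimes_F\mc V$. If $z_2=fz_1$ with $f\in F$, then $(e_1+e_2f)z_1=0$ in $Q$, contrary to Lemma~\ref{lem-bimodule}. So $z_1,z_2$ is a left basis of $\mc V$, and $q$ is a nondegenerate tensor.

The map $W_2\to\mc V\otimes_F\mc V$ kills $W^\circ$ and sends the entries of $M_3M_4$ to $q$ and $vq$. Counting dimensions, we see that
\begin{equation}\label{eq-q}
\text{the image of $W_2$ in }\mc V\otimes_F\mc V\text{ is }\ang{q,vq}.
\end{equation}
By symmetry this image also has the form $\ang{q',q'v}$. So $Fq=Fq'$ is stable under right multiplication by $v$, and $qF=q'F$ is stable under left multiplication by $v$. Hence $Fq=qF$, and $vq=q\,\tau(v)$ for an automorphism $\tau$ of $F$.

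\begin{proposition}\label{prop-scalar}
There is an automorphism $\sigma$ of $F$ such that $ef=\sigma(f)e$ for all $e\in\mc V$ and $f\in F$.
\end{proposition}

\begin{proof}
For $f\in F$, let $f_l,f_r\in\End_\kk(\mc V)$ be left and right multiplication by $f$. Let $L$ be the commutative ring generated by the fields $F_l$ and $F_r$. It is generated by $v_r$ over $F_l$, and by $v_l$ over $F_r$. If $L=F_l$, then also $L=F_r$, since $\mc V$ has dimension 2 over both fields; this gives the proposition.

Otherwise $\mc V$ is a free $L$-module of rank 1, and $L$ has dimension 2 over each of $F_l$ and $F_r$. We will construct an invariant family on the curve defined by $L$. The construction is a birational form of the point scheme of a noncommutative $\PP^1$-bundle \cite{VdB}.

Identify $\mc V$ with $L$. Then $\mc V\otimes_F\mc V=L\otimes_FL$, where $F$ acts through $F_r$ on the first factor and through $F_l$ on the second. As $F$-algebras, the first factor is generated by $\lambda:=v_l$ and the second by $\mu:=\tau(v)_r$. We have $(\lambda\otimes1)q=(1\otimes\mu)q$. Since $q$ is nondegenerate, $\lambda$ and $\mu$ have the same characteristic polynomial over $F$.

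Let $\bar\lambda:=\operatorname{tr}(\lambda)-\lambda$. There is thus an automorphism $\theta$ of $L$ with $\theta(f_l)=f_r$ and $\theta(\mu)=\bar\lambda$. In the ring
\[
L\otimes_FL=L[\mu]/\bigl((\mu-\lambda)(\mu-\bar\lambda)\bigr),
\]
the element $q$ is killed by $\mu-\lambda$, so it is a multiple of $\mu-\bar\lambda$. Hence $q$ and $vq$ lie in the kernel of $l\otimes l'\mapsto l\,\theta(l')$. By \eqref{eq-q}, the inclusion $V\subseteq L$ defines a homomorphism $A\to L[t;\theta]$.

Let $C$ be the smooth projective curve with $\kk(C)=L_{red}$, and let $\rho$ be its automorphism with $\rho^*=\theta$. The elements $e_1,e_2$ span $L$ over $F_r$, so they do not both vanish on any component of $C$. Thus we have an invariant family. Let $\mc M$ be the invertible sheaf of rational functions generated by $V$.

By Proposition~\ref{prop-family}(1), $z_1$ and $z_2$ generate $\mc M$. The relation $e_1\rho^*z_1+e_2\rho^*z_2=0$ shows that the subsheaf of $\mc M$ generated by $e_1,e_2$ is isomorphic to $\rho^*\mc M$. It has the same total degree as $\mc M$, so it equals $\mc M$. But $ve_1$ and $ve_2$ are also sections of $\mc M$. So $v_l$ is a regular function on $C$, although it is nonconstant on every component. This is a contradiction.
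\end{proof}

\begin{corollary}\label{cor-Abar}
We have $\Abar\cong R(\varphi)$, for some $\varphi$ as in \eqref{eq-R}.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop-scalar}, $e_1,e_2$ is also a left basis of $\mc V$, so $V=U\oplus vU$. Put $t:=e_1$ and $u:=e_2e_1^{-1}$. Then $u$ commutes with $F$, and $V=\ang{1,u,v,uv}t$.

Write $q=\sum q_{ij}\,e_i\otimes e_j$. Then $q_{ij}\in\ang{1,\sigma(v)}$ and $\det(q_{ij})\neq0$. Since $q$ maps to zero in $Q$,
\[
tut^{-1}=-\frac{q_{21}u+q_{11}}{q_{22}u+q_{12}}.
\]
So conjugation by $t$ is an automorphism $\varphi$ of the field $F(u)$. By \eqref{eq-growth}, $u$ is transcendental over $F$. Clearing the denominator of $\sigma(v)$ puts $\varphi$ in the form \eqref{eq-R}, with $\Delta$ corresponding to $\det(q_{ij})$.
\end{proof}

\section{Completing the proofs of Theorems~\ref{thm-main} and~\ref{thm-strong}}\label{sec-complete}

We keep the notation of Section~\ref{sec-ruled}. It remains to study the zeros of $\Delta$ and to show that $N=0$.

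Let $\PP^1$ be the line with function field $F$, and write $\sigma$ also for its automorphism inducing $\sigma$ on $F$. Let $\mc L\cong\mc O(1)$ be the sheaf generated by $1$ and $v$, so that $V=H^0(\PP^1,\mc L)\otimes U$. The coefficients $q_{ij}$ are sections of $\sigma^*\mc L$. Hence for each $c\in\PP^1$ we have a tensor $q(c)\in U\otimes U$, defined up to a nonzero scalar. It is degenerate exactly at the zeros of $\Delta$.

Evaluation at $c$ identifies $\PP(U^*)$ with a line $\Lambda_c\subseteq\PP(V^*)$. By \eqref{eq-q}, the relations restrict on $\Lambda_c\times\Lambda_{\sigma c}$ to the multiples of $q(c)$. Corollary~\ref{cor-lines} therefore shows that
\begin{equation}\label{eq-orbit}
\text{each zero of $\Delta$ has an infinite $\sigma$-orbit.}
\end{equation}

\begin{proposition}\label{prop-domain}
In type $(2,2,2)$ we have $N=0$.
\end{proposition}

\begin{proof}
Let $\mc T_n:=\mc L\otimes\sigma^*\mc L\otimes\dots\otimes(\sigma^{n-1})^*\mc L\otimes U^{\otimes n}$. The natural map $V^{\otimes n}\to H^0(\mc T_n)$ is onto. The sections $q$ and $vq$ define a map $\mc L\to\mc T_2$. Let $\mc E_n$ be the quotient of $\mc T_n$ by the images of this map, inserted in each of the $n-1$ possible positions.

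Then $B:=\bigoplus_nH^0(\mc E_n)$ is a graded algebra, and \eqref{eq-q} gives a homomorphism $A\to B$. It is surjective, because the kernel of $\mc T_n\to\mc E_n$ is a quotient of a sum of copies of $\mc O(n-1)$ and so has no $H^1$. For $n\geq2$ there are exact sequences
\begin{equation}\label{eq-E}
\mc L\otimes(\sigma^2)^*\mc E_{n-2}\to\mc T_1\otimes\sigma^*\mc E_{n-1}\to\mc E_n\to0.
\end{equation}

We claim that each $\mc E_n$ is locally free. Let $d_n(c)$ be the dimension of its fiber at $c$. This fiber is $U^{\otimes n}$ modulo the relations $q(c),q(\sigma c),\dots,q(\sigma^{n-2}c)$ in consecutive positions. If these are all nondegenerate, successive changes of basis turn them into commutators, and $d_n(c)=n+1$. So $\mc E_n$ has rank $n+1$.

Put $\delta_n(c):=d_n(c)-d_{n-1}(\sigma c)$. By \eqref{eq-E},
\[
\delta_n(c)\geq\delta_{n-1}(\sigma c)\geq\dots\geq\delta_1(\sigma^{n-1}c)=1.
\]
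Suppose that $\mc E_n$ has torsion at $c$, so that $d_n(c)>n+1$. Then $\delta_n(c)\geq2$, and hence $\mc E_{n+i}$ has torsion at $\sigma^{-i}c$ for every $i\geq0$. These points are distinct by \eqref{eq-orbit}, since the orbit of $c$ contains a zero of $\Delta$. On the other hand, the torsion sections form a right ideal of the noetherian ring $B$. This ideal is finitely generated, and right multiplication does not enlarge the support of a section. So only finitely many points support torsion, and this contradiction proves the claim.

Comparing ranks, we now see that the first map in \eqref{eq-E} is injective. Hence
\[
\chi(\mc E_n)-2\chi(\mc E_{n-1})+\chi(\mc E_{n-2})=n+1.
\]
As $\chi(\mc E_0)=1$ and $\chi(\mc E_1)=4$, we get $\dim B_n\geq\chi(\mc E_n)=\binom{n+3}3=\dim A_n$. So $A\cong B$, and $A_n$ embeds in the generic fiber of $\mc E_n$. That fiber has dimension $n+1$ over $F$, and it maps onto
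\[
\mc V^n=\prod_{i=0}^{n-1}\bigl(F+F\varphi^i(u)\bigr)\,t^n\subseteq Q_n.
\]
Each $\varphi^i(u)$ is a fractional linear function of $u$ over $F$, so this space also has dimension $n+1$. Thus $A\to Q$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
The Hilbert series is given by Proposition~\ref{prop-hilbert}. If $A$ is AS-regular, then it is a domain, by the theorem that a noetherian regular algebra whose global dimension and GK-dimension are both 4 is a domain \cite[Theorem~3.9]{ATV2}. Otherwise $A$ has type $(2,2,2)$, by Propositions~\ref{prop-types} and~\ref{prop-no343}. Then $A\cong R(\varphi)$ by Corollary~\ref{cor-Abar} and Proposition~\ref{prop-domain}, and the claim about $\Delta$ is \eqref{eq-orbit}.
\end{proof}

For the remaining theorems we need the following result of Artin and Zhang.

\begin{theorem}[{\cite[\S E4]{AZ}}]\label{thm-AZ}
Let $A$ be a strongly noetherian graded algebra, and fix a finitely generated graded module $M$ and a Hilbert function $h$. The quotients of $M$ with Hilbert function $h$ are parametrized by a projective scheme. For $n\gg0$, truncation identifies this scheme with the scheme of quotients of $M/M_{>n}$ whose Hilbert function agrees with $h$ in degrees at most $n$.
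\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm-strong}]
The hypotheses are preserved by extension to the algebraic closure, and regularity descends, so we may assume that the field is algebraically closed. In global dimension at most 3 the result follows from \cite{SZ1,SZ2}.

Suppose that $A$ has global dimension 4 and is not regular, so that it has type $(2,2,2)$. A sequence of points $p_i\in\Lambda_{\sigma^ic}$, $i\geq0$, with $q(\sigma^ic)(p_i,p_{i+1})=0$ defines a point module. Given either of $p_i$ and $p_{i+1}$, this equation can be solved for the other. For any $n$, choose $c$ so that $\sigma^nc$ is a zero of $\Delta$, and choose $p_n$ with $q(\sigma^nc)(p_n,\cdot)=0$. Then $p_n$ extends to a sequence $p_0,\dots,p_n$, and $p_{n+1}$ may be chosen freely on a line. So there is no $n$ such that point modules are determined by their truncations at $n$. By Theorem~\ref{thm-AZ}, $A$ is not strongly noetherian.
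\end{proof}

\section{Higher global dimension}

In this section $A$ is strongly noetherian, generated in degree 1, and of finite global dimension $d$. As in Proposition~\ref{prop-hilbert}, the zeros of the polynomial $p(s)=1/h_A(s)$ lie on the unit circle, so they are roots of unity. Hence a finitely generated graded module of GK-dimension 1 has an eventually periodic Hilbert function.

Call a locally finite $\ZZ$-graded left module $M$ \emph{full} if $\dim M_n$ is a periodic function of $n\in\ZZ$ and $A_1M_n=M_{n+1}$ for all $n$. Full right modules are defined in the same way. We write $M^\vee$ for the graded dual. The device of extending a module backwards by extending its dual forwards is used for point modules in \cite{RZ}.

\begin{lemma}\label{lem-full}
\begin{enumerate}
\item If $M$ is full, then so is $M^\vee$, and $\kk\otimes^L_AM=0=\RHom_A(\kk,M)$.
\item If $M'$ is a finitely generated graded left module of GK-dimension $1$, then there is a full module $M$ with $M_{\geq n}\cong M'_{\geq n}$ for $n\gg0$.
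\end{enumerate}
\end{lemma}

\begin{proof}
(1). Shift each $M_{\geq n}$ to begin in degree 0. These modules are generated in degree 0 and have only finitely many Hilbert functions. By Theorem~\ref{thm-AZ}, they are fibers of finitely many flat families $\mc N$ over affine schemes $\operatorname{Spec}C$ of finite type.

Since $A\otimes C$ is noetherian, each $\Tor_i^A(\kk,\mc N)$ vanishes in large degree. In such a degree the complex computing it is a bounded exact complex of flat $C$-modules, so it is exact on every fiber. Thus there is an $m$, independent of $n$, such that $\Tor^A_i(\kk,M_{\geq n})$ vanishes in degrees at least $n+m$. Letting $n\to-\infty$ gives $\kk\otimes^L_AM=0$.

In particular $\Tor_d^A(\kk,M)=0$, so $M$ has zero socle. This means that $M^\vee$ is full. By symmetry $M^\vee\otimes^L_A\kk=0$, which is dual to $\RHom_A(\kk,M)=0$.

(2). Choose $n$ so that $M'_{\geq n}$ has zero socle and a periodic Hilbert function. For $m\gg n$, the dual of $M'_{\geq n}/M'_{>m}$ is a right module generated in degree $-m$. By Theorem~\ref{thm-AZ}, it extends uniquely to a module $T^{(m)}$ generated in degree $-m$ whose Hilbert function continues periodically. By uniqueness $T^{(m+1)}_{\geq-m}\cong T^{(m)}$. The union of the $T^{(m)}$ is a full right module, and we take $M$ to be its dual.
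\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-higher}]
Let $\Omega:=\RHom_A(\kk_A,A)$. This is a perfect complex of left modules, and $\RHom_A(\Omega,M)\cong\kk\otimes^L_AM$ for every left module $M$.

Suppose that some $H^j(\Omega)$ is infinite-dimensional, and take $j$ maximal. By hypothesis and Lemma~\ref{lem-full}(2), there is a nonzero map from a tail of $H^j(\Omega)$ to a full module $M$. By Lemma~\ref{lem-full}(1), $\RHom_A(-,M)$ kills all finite-dimensional modules. So this map extends to $H^j(\Omega)$, and also
\[
\RHom_A(\tau_{\leq j}\Omega,M)\cong\RHom_A(\Omega,M)\cong\kk\otimes^L_AM=0.
\]
But the cohomology of the left side in degree $-j$ is $\Hom_A(H^j(\Omega),M)\neq0$. So $\Omega$ has finite-dimensional cohomology.

The rest is standard; compare \cite{Jo}. If $H^j(\Omega)$ is the lowest nonzero cohomology module, then $\Tor_d^A(\kk,H^j(\Omega))\neq0$. This group is the cohomology of $\kk\otimes^L_A\Omega=\RHom_A(\kk,\kk)$ in degree $j-d$, so $j=d$. The Hilbert series of $H^d(\Omega)$ is then $\pm p(s^{-1})/p(s)$, which is a monomial. Thus $\Ext^d_A(\kk,A)$ is one-dimensional, and $A$ is AS-regular.
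\end{proof}

We end with the questions that our methods leave open. The proof above shows that a counterexample to the question of Rogalski and Sierra, which must have global dimension at least 5, would have an infinite-dimensional module $\Ext^j_A(\kk,A)$ with no graded quotient of GK-dimension 1. We do not know whether this can happen. We have also not determined exactly which of the algebras $R(\varphi)$ are noetherian; by \cite{RS}, some are and some are not. Finally, in dimension 4 a non-regular algebra carries a commutative ruling, which can be read off from its last syzygy. Does every noetherian algebra of finite global dimension that is not regular fiber in some similar way over a commutative base?

\end{document}
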